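\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[$p$-adic characters of closed surfaces]{Ergodic decomposition for $p$-adic characters of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class group action on the $SL(2,\Q_p)$-characters of a closed surface is decomposed into ergodic components. Near any faithful character, bounded or not, the orbit closure is cut out by the traces of a canonical multicurve. On a non-empty open set the action is completely integrable, so the $p$-adic counterpart of Goldman's ergodicity conjecture fails. As an application, rational surfaces whose simple closed geodesics have distinct lengths are dense in Teichm\"uller space.
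\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g>1$, with fundamental group $\pi$ and mapping class group $\Gamma$. On the $PSL(2,\R)$-characters of $\pi$, only two kinds of behaviour are expected from $\Gamma$, and the Euler number decides between them:
\begin{enumerate}
\item on the two Teichm\"uller components the action is proper;
\item on each of the other components the action is ergodic.
\end{enumerate}
The second statement is Goldman's conjecture \cite{G06}. March\'e and Wolff \cite{MW} settled genus two, where Euler number $e=0$ is an exception. For $g>2$ it has been proved by Lin \cite{Lin} when $e=0$ and by Wan \cite{Wan} when $0<|e|\le g-1$.

In the coordinates of Penner \cite{Penner}, which Kashaev extended to other Euler numbers \cite{K05} and to closed surfaces \cite{K14}, mapping classes act by rational formulas. The action is thus defined over $\Q$, and its ergodic theory can be studied over every completion of $\Q$. In this paper we treat the fields $\Q_p$.

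Most of what is known concerns representations into the compact group $SL(2,\Z_p)$. There Golsefidy and Tamam \cite{GT} prove that infinite orbits have open closure, apart from explicit exceptions. Markov surfaces, which correspond to the one-holed torus and the four-holed sphere, have been studied by Cantat and Jang \cite{CJ} and, tropically, by Jang \cite{Jang}. For free groups of rank at least three, Glasner \cite{Glasner} proves that the automorphism group is ergodic on the representations with dense image in $PSL(2,\Q_p)$. One might therefore expect $\Gamma$ to be ergodic on dense representations once a discrete invariant, such as an Euler class, is fixed. We show that there are continuous invariants, and we find all of them.

Put $G\equiv SL(2,\Q_p)$ and $n\equiv3g-3$. Let $X$ be the set of characters of absolutely irreducible representations $\pi\to G$. We use the same letter for a representation and its character. The set $X$ is a $p$-adic analytic manifold of dimension $2n$. It carries Goldman's symplectic form $\omega$ \cite{G84} and the $\Gamma$-invariant measure $\mu\equiv|\omega^n|$. Almost every character is faithful.

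Let $\cS$ be the set of isotopy classes of essential simple closed curves in $S$, and let $i(\cdot,\cdot)$ be the geometric intersection number. For $\beta\in\cS$ we define
\begin{equation}
f_\beta\colon X\to\Q_p,\quad \rho\mapsto\tr\rho(\beta),\qquad
E_\beta\equiv f_\beta^{-1}(\Z_p).
\end{equation}
The set $E_\beta$ is open and closed, and we call $\beta$ \emph{elliptic} for $\rho$ if $\rho\in E_\beta$. The \emph{canonical multicurve} of $\rho$ consists of the elliptic curves that cross no elliptic curve:
\begin{equation}\label{eq:C}
C(\rho)\equiv\Big\{c\in\cS\ \Big|\ \rho\in E_c\setminus\bigcup_{i(\beta,c)>0}E_\beta\Big\}.
\end{equation}
Its elements are pairwise disjoint, and it may be empty. The traces of these curves form an unordered list which is constant along every orbit. Our main result says that, locally, nothing else is constant.

\begin{theorem}\label{thm:1}
Let $\rho\in X$ be faithful and $C(\rho)=\{c_1,\dots,c_k\}$. Then $\rho$ lies in a $\Gamma$-invariant locally closed submanifold $\cO(\rho)\subset X$ of codimension $k$. Two such submanifolds are equal or disjoint, and the following statements hold.
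\begin{description}
\item[(i)] Every $\Gamma$-orbit in $\cO(\rho)$ is dense in $\cO(\rho)$, and $\rho$ has a neighborhood $V$ in $X$ such that
\begin{equation}\label{eq:main}
\overline{\Gamma\rho}\cap V=\cO(\rho)\cap V=\{\sigma\in V\mid f_{c_j}(\sigma)=f_{c_j}(\rho),\ 1\le j\le k\}.
\end{equation}
\item[(ii)] Up to a scalar, $\cO(\rho)$ carries exactly one non-zero locally finite $\Gamma$-invariant measure. It is ergodic, and near $\rho$ it is given by
\begin{equation}\label{eq:leray}
\left|\omega^n/(df_{c_1}\wedge\dots\wedge df_{c_k})\right|.
\end{equation}
\item[(iii)] Let $\nu$ be a locally finite $\Gamma$-invariant measure on $X$ for which almost every character is faithful, for instance $\nu=\mu$. Then every invariant Borel set is, up to a $\nu$-null set, a union of submanifolds $\cO(\rho)$. If $\nu$ is ergodic, it is one of the measures in \textup{(ii)}.
\end{description}
\end{theorem}

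\begin{remark}
If $\rho$ is bounded, then all curves are elliptic and $C(\rho)=\emptyset$. In this case part (i) says that the orbit closure is open, the conclusion which \cite{GT} reaches under hypotheses much weaker than faithfulness. If $\rho$ is faithful and unbounded, its image is dense in $G$. Indeed, the image is not free, hence not discrete \cite{Serre}. Being Zariski dense, it then has open closure, and $G$ has no proper unbounded open subgroup \cite{Prasad}.
\end{remark}

The second result shows that many multicurves occur on sets of positive measure.

\begin{theorem}\label{thm:2}\
\begin{description}
\item[(i)] Let $C$ be a multicurve which is empty or cuts $S$ into planar surfaces. Then $C(\rho)=C$ for all $\rho$ in some non-empty open set of unbounded characters.
\item[(ii)] Let $p$ be odd, let $\{c_1,\dots,c_n\}$ be a pants decomposition, and let $m_1,\dots,m_n\ge2$ be integers. On some non-empty open subset of $X$ one has
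\begin{equation}\label{eq:exact}
\max\big(1,|f_\beta|_p\big)=p^{\,\sum_j m_j\, i(\beta,c_j)},\quad\forall\beta\in\cS.
\end{equation}
\end{description}
\end{theorem}

\begin{remark}
Let $W$ be the open set in (i), with $C\ne\emptyset$. On $\Gamma W$ the function $\rho\mapsto\sum_{c\in C(\rho)}f_c(\rho)$ is invariant and locally analytic, and its level sets are null. So there are uncountably many ergodic components of dense representations. If $C$ is a pants decomposition, these components are Lagrangian, and the action on $\Gamma W$ is completely integrable.
\end{remark}

Formula \eqref{eq:exact} has a consequence for hyperbolic surfaces. By McShane and Parlier \cite{MP}, the simple closed geodesics of a Baire generic surface have pairwise distinct lengths. Such a statement gives no information on the countably many rational points of Teichm\"uller space.

\begin{theorem}\label{thm:3}
The surfaces which are uniformized by a subgroup of $SL(2,\Q)$, and whose simple closed geodesics have pairwise distinct lengths, are dense in the Teichm\"uller space of $S$.
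\end{theorem}

On the surfaces that we construct, a simple closed geodesic is already determined by the denominator of its trace.

\begin{remark}
Three questions are left open. We do not describe the orbit closures of non-faithful characters. We do not count the submanifolds $\cO(\rho)$ with given $C(\rho)$ and given traces, beyond the fact that there are at most countably many. We do not decide which multicurves occur besides those in Theorem~\ref{thm:2}.
\end{remark}

The passage from Dehn twists to Hamiltonian flows goes back to Goldman \cite{G97} and Goldman--Xia \cite{GX}, and it is used $p$-adically in \cite{GT,CJ}. The new difficulty is that only elliptic curves give flows, and these curves may be few. We overcome it by working relative to an elliptic pants decomposition. Lemma~\ref{lem:3} rests on the non-vanishing of extremal Fourier coefficients of trace functions, in the spirit of Charles and March\'e \cite{CM}. The link between valuations, trees and intersection numbers is due to Morgan and Shalen \cite{MS}.

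Section~\ref{sec:twists} sets up twist deformations and contains Lemmas~\ref{lem:1}--\ref{lem:3}. Theorems~\ref{thm:1}, \ref{thm:2} and \ref{thm:3} are proved in Sections~\ref{sec:1}, \ref{sec:2} and \ref{sec:3}.

\section{Twists in $SL(2,\Q_p)$}\label{sec:twists}
The variety $\operatorname{Hom}(\pi,SL(2))$ is absolutely irreducible \cite{RBC} and contains the Fuchsian representations. Hence, for $w\in\pi\setminus\{1\}$, the equation $\tr\rho(w)=2$ defines a proper subvariety and a $\mu$-null subset of $X$. So the faithful characters have full measure and are dense. Two non-commuting elements of $\pi$ generate a free group of rank two, which is not solvable. Therefore, if $\rho$ is faithful,
\begin{equation}\label{eq:nocommon}
ww'\ne w'w\ \Rightarrow\ \rho(w)\text{ and }\rho(w')\text{ have no common eigenline over }\overline{\Q}_p.
\end{equation}

\subsection{The tree}
Let $\cB$ be the Bruhat--Tits tree of $G$, and $x_0$ the vertex fixed by $SL(2,\Z_p)$. We use the following standard facts, see \cite[Ch.~II]{Serre}.

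The group $G$ acts without inversions and with open vertex stabilizers. Vertices in the same orbit are at even distance. The translation length $\ell(A)$ of $A\in G$ satisfies
\begin{equation}\label{eq:length}
\max(1,|\tr A|_p)=p^{\ell(A)/2}.
\end{equation}
The ends of $\cB$ are the lines in $\Q_p^2$. For lines $\xi,\xi'$ spanned by primitive vectors $v,v'\in\Z_p^2$, put $\delta(\xi,\xi')\equiv|\det(v,v')|_p$. The rays from $x_0$ to $\xi$ and $\xi'$ have exactly $-\log_p\delta(\xi,\xi')$ edges in common.

Finally, let $A$ have eigenvalues $\lambda^{\pm1}\in\Z_p^*$ with $|\lambda^2-1|_p=p^{-a}\ne0$. The vertices fixed by $A$ are those within distance $a$ of its \emph{axis}, the geodesic joining its eigenlines. The centralizer of $A$ translates this axis by all even amounts.

\begin{lemma}\label{lem:1}
For every $\rho\in X$ there is a pants decomposition of $S$ consisting of elliptic curves.
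\end{lemma}
\begin{proof}
This is the usual transversality argument of Stallings. Triangulate $S$ and choose a piecewise linear $\rho$-equivariant map from the universal cover $\tilde S$ to $\cB$, transverse to the midpoints of the edges. The preimage of the midpoints descends to a finite family of disjoint circles in $S$. The fundamental group of each complementary region fixes a vertex. This remains true after the null-homotopic circles are discarded, since doing so only fills in discs. Hence every curve which can be isotoped off the remaining circles is elliptic. Any pants decomposition containing the classes of these circles will do.
\end{proof}

\subsection{Twist deformations}
Let $C=\{c_1,\dots,c_k\}$ be a multicurve, and let $D$ be the tree dual to its preimage in $\tilde S$. An oriented edge $e$ of $D$ is a co-oriented lift of some curve $c_{j(e)}$. The orientation of $S$ singles out a generator $\gamma_e$ of its stabilizer, with $\gamma_{\bar e}=\gamma_e^{-1}$ and $\gamma_{we}=w\gamma_ew^{-1}$. The generators attached to two distinct unoriented edges do not commute.

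Suppose that elements $z_e\in G$ satisfy
\begin{equation}
z_{\bar e}=z_e^{-1},\qquad z_{we}=\rho(w)z_e\rho(w)^{-1},\quad\forall w\in\pi.
\end{equation}
Such a family amounts to a choice of an element of the centralizer of $\rho(\gamma_e)$ for one edge $e$ over each $c_j$. If $e_1,\dots,e_m$ is the path from $u$ to $v$, put $z(u,v)\equiv z_{e_1}\cdots z_{e_m}$. For a fixed vertex $o$, the formula
\begin{equation}\label{eq:twist}
\rho_z(w)\equiv z(o,wo)\rho(w)
\end{equation}
defines a representation, whose conjugacy class does not depend on $o$. On the stabilizer $\pi_v$ of a vertex $v$ it is the conjugate of $\rho$ by $z(o,v)$.

For a single curve $\beta$, the choice $z_e=\rho(\gamma_e)^m$ gives $T_\beta^m\rho$, where $T_\beta\in\Gamma$ is a Dehn twist about $\beta$. We also use the choice
\begin{equation}\label{eq:flow}
z_e=\exp(t_{j(e)}x_e),\qquad x_e\equiv\rho(\gamma_e)-\rho(\gamma_e)^{-1},
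\end{equation}
for small $t=(t_1,\dots,t_k)$, and we denote the result by $\rho_t$. One has $(\rho_t)_{t'}=\rho_{t+t'}$. Let $H_{c_j}$ be the vector field on $X$ generating the flow in $t_j$. By Goldman's theorem \cite{G86}, with a suitable normalization of $\omega$,
\begin{equation}\label{eq:ham}
\omega(H_\beta,\cdot)=df_\beta,\quad\forall\beta\in\cS.
\end{equation}
This is an algebraic identity defined over $\Q$, so it holds over $\Q_p$.

\begin{lemma}\label{lem:2}
Let $N$ be the order of $SL(2,\Z/p^2\Z)$. For every $\beta\in\cS$ there is an analytic action $s\mapsto\Phi_\beta^s$ of $\Z_p$ on $E_\beta$ with $\Phi^1_\beta=T_\beta^N$. It has the following properties.
\begin{enumerate}
\item If $\rho\in E_\beta$ is faithful, then $\Phi_\beta^s\rho=\rho_{\kappa s}$ for some $\kappa\ne0$ depending on $\rho$ and $\beta$.
\item The point $\Phi_\beta^s\sigma$ lies in $\overline{\Gamma\sigma}$. A locally finite $T_\beta$-invariant measure on a locally closed $\Phi_\beta$-invariant subset of $E_\beta$ is $\Phi_\beta$-invariant.
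\item One has $C(\Phi_\beta^s\sigma)=C(\sigma)$, and $f_c(\Phi_\beta^s\sigma)=f_c(\sigma)$ for $c\in C(\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element $A\in G$ with integral trace preserves a lattice, and so do all nearby elements. On this lattice $A^N\equiv1\bmod p^2$. Hence $A^{Ns}\equiv\exp(s\log A^N)$ is analytic in $A$ and in $s\in\Z_p$. Define $\Phi_\beta^s$ by \eqref{eq:twist} with $z_e=\rho(\gamma_e)^{Ns}$. For $s\in\Z$ this is $T_\beta^{Ns}$, so the group law holds by continuity. The reducible representations form a closed $\Gamma$-invariant set. The flow therefore preserves this set and its complement, and it descends to $E_\beta$.

If $\rho$ is faithful, then $\log\rho(\gamma_e)^N$ is a non-zero traceless polynomial in $\rho(\gamma_e)$. So it equals $\kappa x_e$, where $\kappa\ne0$ does not depend on $e$. This is (1). Statement (2) follows from continuity in $s$ and the density of $\Z$ in $\Z_p$.

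For (3), let $c\in C(\sigma)$. As $\beta$ is elliptic for $\sigma$, we have $i(\beta,c)=0$, so $T_\beta$ fixes $c$ and $f_c$. By \eqref{eq:C}, the characters whose canonical multicurve contains $c$ form a closed set. Hence $c\in C(\Phi^s_\beta\sigma)$, with the same trace. The opposite inclusion is obtained by applying $\Phi_\beta^{-s}$.
\end{proof}

\begin{lemma}\label{lem:3}
Let $\rho$ be faithful, $\{c_1,\dots,c_k\}$ a multicurve, $\beta\in\cS$, and $F(t)\equiv f_\beta(\rho_t)$. If $a_1,\dots,a_k$ are constants such that $\sum_ja_j\,\partial F/\partial t_j$ vanishes near $t=0$, then $a_j=0$ whenever $i(\beta,c_j)>0$.
\end{lemma}
\begin{proof}
Put $m_j\equiv i(\beta,c_j)$ and $m\equiv\sum_jm_j$. We may assume that $m>0$. Represent $\beta$ by an element of $\pi$ and take $o$ on its axis in $D$. The path $e_1,\dots,e_m$ from $o$ to $\beta o$ has $m_j$ edges over $c_j$, and
\begin{equation}
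F(t)=\tr\big(z_{e_1}\cdots z_{e_m}\rho(\beta)\big).
\end{equation}

For each $j$ choose a square root $\theta_j\in\overline{\Q}_p$ of $f_{c_j}(\rho)^2-4$. If $j(e)=j$, the eigenvalues of $x_e$ are $\pm\theta_j$. When $\theta_j\ne0$, let $P_e$ be the spectral projector of $x_e$ for the eigenvalue $\theta_j$, and put $\zeta_j\equiv\exp(\theta_jt_j)$. When $\theta_j=0$, put $P_e\equiv x_e$ and $\zeta_j\equiv t_j$. In these two cases we have, respectively,
\begin{equation}
z_e=\zeta_jP_e+\zeta_j^{-1}(1-P_e),\qquad z_e=1+\zeta_jP_e.
\end{equation}
In both cases $P_e$ has rank one, and its kernel and image are eigenlines of $\rho(\gamma_e)$.

Thus $F$ is a Laurent polynomial in the algebraically independent power series $\zeta_1,\dots,\zeta_k$, of degree at most $m_j$ in $\zeta_j$. The coefficient of $\zeta^{\mathbf m}\equiv\prod_j\zeta_j^{m_j}$ is
\begin{equation}
L=\tr\big(P_{e_1}\cdots P_{e_m}\rho(\beta)\big).
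\end{equation}
Put $e_{m+1}\equiv\beta e_1$, so that $\rho(\beta)$ maps the image of $P_{e_1}$ to that of $P_{e_{m+1}}$. Since all the $P_e$ have rank one, $L$ can vanish only if the image of some $P_{e_{l+1}}$ is the kernel of $P_{e_l}$. This is excluded by \eqref{eq:nocommon}, so $L\ne0$.

By assumption, $F$ is annihilated by
\begin{equation}
\sum_{\theta_j\ne0}a_j\theta_j\zeta_j\frac{\partial}{\partial\zeta_j}+\sum_{\theta_j=0}a_j\frac{\partial}{\partial\zeta_j}.
\end{equation}
The coefficient of $\zeta^{\mathbf m}$ gives $\sum_ja_j\theta_jm_j=0$. The sign of each $\theta_j$ was arbitrary, so $a_jm_j=0$ whenever $\theta_j\ne0$. The first sum therefore annihilates $F$, and hence so does the second. If $\theta_j=0$ and $m_j>0$, the coefficient of $\zeta^{\mathbf m}/\zeta_j$ now gives $a_jm_jL=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:1}
Let $\rho$ be faithful. By Lemma~\ref{lem:1} there is an elliptic pants decomposition $\{c_1,\dots,c_n\}$. A curve of $C(\rho)$ crosses none of the $c_j$, so it is one of them. We number the curves so that $C(\rho)=\{c_1,\dots,c_k\}$. For each $j>k$ we fix an elliptic curve $\alpha_j$ with $i(\alpha_j,c_j)>0$. We write $H_j$ for $H_{c_j}$, and we put $d\equiv2n-k$.

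\subsection{The span of the elliptic flows}
\begin{lemma}\label{lem:4}
The differentials $df_{c_1},\dots,df_{c_n}$ are linearly independent at $\rho$. The vectors $H_\beta(\rho)$, with $\beta$ elliptic for $\rho$, span the $d$-dimensional space $\bigcap_{j\le k}\ker df_{c_j}$.
\end{lemma}
\begin{proof}
For $s\in\Z^n$ put $T^s\equiv\prod_jT_{c_j}^{Ns_j}$. By Lemma~\ref{lem:2}, we have $T^s\rho=\rho_{\kappa s}$, where $\kappa s\equiv(\kappa_js_j)_j$ and all $\kappa_j\ne0$. For $\beta\in\cS$, the function $f_\beta\circ T^s$ is the trace function of a simple curve $\beta_s$. The map $T^s$ preserves $\omega$ and each $f_{c_j}$, hence each $H_j$. So, with $F(t)=f_\beta(\rho_t)$ and $v=\sum_ja_jH_j(\rho)$, we have
\begin{equation}\label{eq:key}
f_{\beta_s}(\rho)=F(\kappa s),\qquad df_{\beta_s}(v)=\sum_ja_j\frac{\partial F}{\partial t_j}(\kappa s).
\end{equation}
For any $r$, the points $\kappa s$ with $s\in p^r\Z^n$ are dense in a neighborhood of $0$. Lemma~\ref{lem:3} therefore yields the implication
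\begin{equation}\label{eq:impl}
df_{\beta_s}(v)=0\ \ \forall s\in p^r\Z^n\quad\Rightarrow\quad a_j\,i(\beta,c_j)=0\ \ \forall j.
\end{equation}

Taking $v=0$ and letting $\beta$ vary, we see that the $H_j(\rho)$ are independent. By \eqref{eq:ham}, so are the $df_{c_j}$. Since $df_{c_l}(H_j)=0$, the $H_j(\rho)$ span a Lagrangian subspace.

Let $E$ be the span of the $H_\beta(\rho)$ with $\beta$ elliptic, and let $v$ be $\omega$-orthogonal to $E$. This means that $df_\beta(v)=0$ for all elliptic $\beta$. As $E$ contains the above Lagrangian subspace, we can write $v=\sum_ja_jH_j(\rho)$. Let $j>k$ and $\beta=\alpha_j$. By the first equality in \eqref{eq:key} and the continuity of $F$, the curves $\beta_s$ with $s\in p^r\Z^n$ are all elliptic for $\rho$ when $r$ is large. Hence \eqref{eq:impl} gives $a_j=0$.

The orthogonal of $E$ thus has dimension at most $k$, and $\dim E\ge d$. On the other hand, every elliptic curve is disjoint from $c_1,\dots,c_k$, so $E\subset\bigcap_{j\le k}\ker df_{c_j}$.
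\end{proof}

\subsection{Boxes}
Choose elliptic curves $\beta_1,\dots,\beta_d$ such that the $H_{\beta_l}(\rho)$ form a basis of the space in Lemma~\ref{lem:4}. Their flows preserve the map
\begin{equation}
u\equiv\big(f_{c_j}-f_{c_j}(\rho)\big)_{1\le j\le k}.
\end{equation}
By Lemmas~\ref{lem:2} and \ref{lem:4}, we can complete $u$ to analytic coordinates $(y,u)\in\Q_p^d\times\Q_p^k$ centered at $\rho$, in which the velocity of $\Phi_{\beta_l}$ at $\rho$ is $\partial/\partial y_l$. For small $s,y,u$, the composition $\Psi_s\equiv\Phi_{\beta_1}^{s_1}\circ\dots\circ\Phi_{\beta_d}^{s_d}$ has the form
\begin{equation}
\Psi_s(y,u)=\big(y+s+R(s,y,u),\,u\big),
\end{equation}
where $R$ is a convergent power series without terms of degree less than two.

Put $B\equiv p^r\Z_p^d$ and $V\equiv B\times p^r\Z_p^k$. We take $r$ so large that all the curves $c_j,\alpha_j,\beta_l$ are elliptic on $V$, and that $p^{-r}R(p^rs,p^ry,p^ru)$ has coefficients in $pZ$, where $Z=\Z_p$, tending to zero. If $u$ and one of the variables $s,y\in B$ are fixed, then $y+s+R(s,y,u)$ is an isometry of $B$ as a function of the other variable. An isometry of the compact group $B$ is bijective and preserves its Haar probability measure $dy$.

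We call $V$ a \emph{box} centered at $\rho$, and the sets $B\times\{u\}$ its \emph{plaques}. We have shown that
\begin{equation}\label{eq:plaque}
\{\Psi_s\sigma\mid s\in B\}\text{ is the plaque of }\sigma,\quad\forall\sigma\in V.
\end{equation}
If a finite measure $\nu$ on $V$ is invariant under all $\Psi_s$, then for continuous $h$ we have
\begin{equation}
\int h\,d\nu=\iint h(\Psi_s(y,u))\,ds\,d\nu(y,u)=\iint h(y',u)\,dy'\,d\nu(y,u),
\end{equation}
that is,
\begin{equation}\label{eq:product}
\nu=dy\otimes u_*\nu.
\end{equation}

\subsection{Part (i)}
Consider the equivalence relation on $X$ generated by $\Gamma$ and by all the flows $\Phi_\beta$. We define $\cO(\rho)$ as the class of $\rho$. By Lemma~\ref{lem:2}, the closure of an orbit contains the class of each of its points. So every orbit in $\cO(\rho)$ is dense in $\cO(\rho)$, and therefore
\begin{equation}\label{eq:saturate}
\cO(\rho)=\Gamma\,(\cO(\rho)\cap V).
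\end{equation}

By the same lemma, the cardinality of $C(\sigma)$ and the unordered list of its traces are constant on $\cO(\rho)$. For $\sigma\in V$ the curves $c_j$ and $\alpha_j$ are elliptic, so $C(\sigma)\subset\{c_1,\dots,c_k\}$. If also $\sigma\in\cO(\rho)$, this inclusion is an equality, and $u(\sigma)$ belongs to a finite set independent of $\sigma$. After increasing $r$, we may assume that $0$ is the only point of this set in $p^r\Z_p^k$.

Together with \eqref{eq:plaque}, this gives $\cO(\rho)\cap V=B\times\{0\}$. This set is closed, and $\Gamma\rho\subset\cO(\rho)\subset\overline{\Gamma\rho}$, so \eqref{eq:main} follows. By \eqref{eq:saturate}, $\cO(\rho)$ is a closed submanifold of codimension $k$ in the open set $\Gamma V$.

\subsection{Part (ii)}
Near any $\sigma\in\cO(\rho)$, formula \eqref{eq:leray} with the curves of $C(\sigma)$ defines a measure on $\cO(\rho)$. This definition involves no choice, so it gives a locally finite invariant measure $\mu_{\cO(\rho)}$.

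Any locally finite invariant measure on $\cO(\rho)$ is preserved by the flows, by Lemma~\ref{lem:2}. By \eqref{eq:product}, its restriction to $B\times\{0\}$ is a multiple of $dy$. By \eqref{eq:saturate}, this restriction determines it. This proves uniqueness. Ergodicity follows by restricting $\mu_{\cO(\rho)}$ to an invariant set.

\subsection{Part (iii)}
For a multicurve $C$, let $X_C$ be the Borel set of faithful characters with canonical multicurve $C$. There are countably many $C$, and each $X_C$ is covered by countably many boxes $V$ centered at points of $X_C$. It is therefore enough to examine the sets $X_C\cap V$.

By Lemma~\ref{lem:2}, the restriction of $\nu$ to $V$ has the form \eqref{eq:product}. If $\sigma\in X_C\cap V$, the plaque of $\sigma$ lies in $\cO(\sigma)$ by \eqref{eq:plaque}, and it has the same dimension. So it is open in $\cO(\sigma)$, and $\mu_{\cO(\sigma)}$ is equivalent to $dy$ on it.

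Let $A$ be an invariant Borel set, and let $A'$ be the union of those $\cO(\sigma)$ in which $A$ has full measure. Let $h(u)$ be the $dy$-measure of $A$ in the plaque $B\times\{u\}$. By part (ii), on $X_C\cap V$ the function $h(u)$ is the indicator function of $A'$. By Fubini's theorem, on the union of the plaques where $h\in\{0,1\}$ it agrees $\nu$-almost everywhere with the indicator function of $A$. Hence $A$ and $A'$ differ by a null set.

Now let $\nu$ be ergodic. The unordered list of traces of $C(\sigma)$ is then almost everywhere constant. Choose $C$ and $V$ with $\nu(X_C\cap V)>0$. Up to a null set, $u$ takes finitely many values on $X_C\cap V$. So the plaque of some $\sigma\in X_C$ has positive measure. By ergodicity, $\nu$ is carried by $\cO(\sigma)$, and part (ii) applies. \qed

\section{Proof of Theorem~\ref{thm:2}}\label{sec:2}
\subsection{Gluing at a large distance}
Let $C=\{c_1,\dots,c_k\}$ cut $S$ into planar pieces, and let $D$ be its dual tree. Two distinct edges $e,e'$ at a vertex $v$ form a \emph{simple turn} if the corresponding lines in $\tilde S$ are joined by a lift of a simple arc of the piece.

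Fix $\lambda\in\Z_p^*$ with $|\lambda^2-1|_p=p^{-a}\ne0$. Let $\eta\colon\pi_v\to SL(2,\Z_p)$ be a representation such that $\eta(\gamma_e)$ has eigenvalues $\lambda^{\pm1}$ for every edge $e$ at $v$. A \emph{framing} of $\eta$ is a $\pi_v$-equivariant choice of an eigenline $\xi_e$ of each $\eta(\gamma_e)$. For an integer $b\ge0$, we call $\eta$ \emph{$b$-transverse} if
\begin{equation}
\delta(\xi_e,\xi_{e'})\ge p^{-b}
\end{equation}
for every framing and every simple turn $e,e'$. Such a representation is absolutely irreducible, as one sees from a turn between two different holes.

\begin{lemma}\label{lem:5}
Suppose that every piece has a $b$-transverse representation, with the same $\lambda$. Let $m_1,\dots,m_k>a+b$ be integers. Then there is a non-empty open subset of $X$ on which each $f_{c_j}^2-4$ is a non-zero square and
\begin{equation}\label{eq:bounds}
2\sum_j(m_j-b)\,i(\beta,c_j)\le\ell(\rho(\beta))\le2\sum_jm_j\,i(\beta,c_j),\quad\forall\beta\in\cS.
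\end{equation}
\end{lemma}
\begin{proof}
All elements of $G$ with eigenvalues $\lambda^{\pm1}$ are conjugate in $G$. So there is a representation $\rho$ of $\pi$ whose restrictions to the pieces are $G$-conjugate to the given ones. Transporting $x_0$ by the conjugating elements, we get an equivariant map $\varphi$ from the vertices of $D$ to the orbit $Gx_0$. A twist \eqref{eq:twist} replaces $\varphi(v)$ by $z(o,v)\varphi(v)$. For an edge $e$ from $u$ to $v$, it changes the distance between the images of $u$ and $v$ to $\operatorname{dist}(\varphi(u),z_e\varphi(v))$.

The vertices $\varphi(u)$ and $\varphi(v)$ are fixed by $\rho(\gamma_e)$. So their distances $a_u,a_v$ from its axis are at most $a$. Let $h$ be the signed distance between their projections to the axis. If $z_e$ translates the axis by $2l$ and $h+2l\ne0$, the new distance is $a_u+a_v+|h+2l|$. This number is even, and it takes every even value greater than $2a$.

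After a twist we may thus assume that every edge over $c_j$ is mapped to a segment of length $2m_j$. Seen from either end, this segment follows the ray to an eigenline of $\rho(\gamma_e)$ for at least $2m_j-a>b$ steps. At each vertex these eigenlines form a framing. By transversality, the two segments of a simple turn have at most $b$ edges in common.

If $\beta\in\cS$ does not cross $C$, then it fixes a vertex of $D$, and $\ell(\rho(\beta))=0$. Otherwise, any two consecutive edges of its axis in $D$ form a simple turn. The image of this axis is a periodic chain of segments of length greater than $2b$, which backtracks by at most $b$ at each junction. Removing the backtracking leaves a geodesic translated by $\rho(\beta)$. This proves \eqref{eq:bounds} for $\rho$.

It remains to perturb $\rho$. Choose representatives $v$ of the $\pi$-orbits of vertices. For each of them, choose finitely many neighbors $wv'$ which represent the $\pi_v$-orbits of edges at $v$, where $v'$ is again a representative. Let $\rho'$ be so close to $\rho$ that $\rho'(w)\varphi(v')=\rho(w)\varphi(v')$ for these $w$, and that the generators of $\pi_v$ act in the same way under $\rho$ and $\rho'$ on the ball of radius $2\max m_j$ about $\varphi(v)$. This ball is invariant under $\rho(\pi_v)$, so the whole group $\pi_v$ acts on it in the same way.

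Hence $\varphi'(wv)\equiv\rho'(w)\varphi(v)$ is a well defined $\rho'$-equivariant map, and it agrees with $\varphi$ on each representative and on all its neighbors. The previous paragraph applies to $\rho'$. Finally, $f_{c_j}(\rho)^2-4=(\lambda-\lambda^{-1})^2$, the non-zero squares form an open set, and the projection from representations to $X$ is open.
\end{proof}

\subsection{Pairs of pants}
Put $\tau\equiv\lambda+\lambda^{-1}$ and
\begin{equation}\label{eq:pants}
A_1\equiv\begin{pmatrix}\lambda&1\\0&\lambda^{-1}\end{pmatrix},\quad
A_2\equiv\begin{pmatrix}\lambda^{-1}&0\\ \tau-2&\lambda\end{pmatrix},\quad
A_3\equiv(A_1A_2)^{-1}.
\end{equation}
These matrices have trace $\tau$ and define a representation $\eta$ of the group of a pair of pants. One computes
\begin{equation}\label{eq:comm}
\tr[A_1,A_2]-2=-(\tau-2)^2(\tau+1).
\end{equation}

A pair of pants has six classes of essential simple arcs, hence six orbits of simple turns. In each of them, either $\gamma_e$ and $\gamma_{e'}$ generate $\pi_v$, or $e'=we$ where $\gamma_e$ and $w$ generate $\pi_v$. In both cases an equality $\xi_e=\xi_{e'}$ would give an invariant line. Thus $\eta$ is $b$-transverse for some $b$ whenever \eqref{eq:comm} is non-zero. The same argument modulo $p$ shows that $\eta$ is $0$-transverse whenever \eqref{eq:comm} is a unit.

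\subsection{Spheres with more holes}
Here there are infinitely many simple arcs. We control them by staying close to the trivial representation, where only their homology classes matter.

\begin{lemma}\label{lem:6}
Let $m\ge4$. For every sufficiently small $\epsilon\ne0$, the sphere with $m$ holes has a $b$-transverse representation with $\lambda=\exp(\epsilon^2)$, for some $b$.
\end{lemma}
\begin{proof}
Let $\gamma_1,\dots,\gamma_m$ be boundary generators with product $1$. Fix distinct $y_1,\dots,y_m\in\Z_p$. Call a pair $(l,I)$ \emph{admissible} if $I$ is a non-empty proper subset of $\{1,\dots,m\}\setminus\{l\}$. We first look for $h_1,\dots,h_m\in\Z_p$ such that
\begin{equation}\label{eq:moments}
\sum_jh_j=\sum_jh_jy_j=\sum_jh_jy_j^2=0
\end{equation}
and, for all admissible pairs,
\begin{equation}\label{eq:generic}
q_{l,I}\equiv\sum_{j\in I}h_j(y_j-y_l)^2\ne0.
\end{equation}

Suppose that the linear form $q_{l,I}$ vanishes on all solutions of \eqref{eq:moments}. Then some polynomial $Q$ of degree at most two satisfies $Q(y_j)=(y_j-y_l)^2$ for $j\in I$ and $Q(y_j)=0$ for $j\notin I$. If $|I|=1$, then $Q$ has $m-1\ge3$ roots, and so $Q=0$. If $|I|\ge2$, then $Q$ agrees with $(y-y_l)^2$ at three points, and so $Q=(y-y_l)^2$. Both conclusions contradict the prescribed values. Hence the required $h_j$ exist. They are non-zero, since $I$ can be a singleton.

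The nilpotent matrices
\begin{equation}
N_j\equiv h_j\begin{pmatrix}y_j&-y_j^2\\1&-y_j\end{pmatrix}
\end{equation}
are pairwise non-proportional and have sum zero. The kernel of $N_j$ is spanned by $v_j\equiv(y_j,1)$, and $\det(N_jv_l,v_l)=-h_j(y_j-y_l)^2$.

For traceless $Y_1,\dots,Y_{m-1}$ near $N_1,\dots,N_{m-1}$ and small $\epsilon$, define $Y_m$ by
\begin{equation}
\exp(\epsilon Y_1)\cdots\exp(\epsilon Y_m)=1.
\end{equation}
It extends analytically to $\epsilon=0$, where it equals $-\sum_{j<m}Y_j$. At $\epsilon=0$ and $Y_j=N_j$, the map
\begin{equation}
(Y_1,\dots,Y_{m-1})\mapsto(\det Y_1,\dots,\det Y_m)
\end{equation}
is a submersion. Indeed, a linear relation between its differentials, with coefficients $a_j$, means that $a_jN_j=a_mN_m$ for all $j$, so it is trivial. By the implicit function theorem, there are $Y_j(\epsilon)$ tending to $N_j$ with $\det Y_j(\epsilon)=-\epsilon^2$. We set $\eta(\gamma_j)\equiv\exp(\epsilon Y_j(\epsilon))$. Its eigenvalues are $\lambda^{\pm1}$, and its eigenlines tend to the line of $v_j$ as $\epsilon\to0$.

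The image of $\eta$ is congruent to $1$ modulo $\epsilon$, and $w\mapsto(\eta(w)-1)/\epsilon$ is a homomorphism modulo $\epsilon$. So, if $w$ is homologous to $\sum_jn_j\gamma_j$, the ultrametric inequality gives
\begin{equation}\label{eq:firstorder}
\eta(w)=1+\epsilon\sum_jn_jN_j+o(\epsilon),
\end{equation}
uniformly in $w$.

For a simple turn between different holes $j$ and $l$, it follows that $\delta(\xi_e,\xi_{e'})=|y_j-y_l|_p$ once $\epsilon$ is small. An essential simple arc from the hole $l$ to itself separates the other holes into two non-empty sets. Up to the action of $\pi_v$, its turn is therefore $e,we$, where $\gamma_e=\gamma_l^{\pm1}$ and $w$ is homologous to $\pm\sum_{j\in I}\gamma_j$ with $(l,I)$ admissible. By \eqref{eq:firstorder}, once $\epsilon$ is small we have $\delta(\xi_e,\eta(w)\xi_e)=|\epsilon\, q_{l,I}|_p$. In both cases the required smallness does not depend on the turn. So $\delta$ takes finitely many values on simple turns, all of them non-zero.
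\end{proof}

\subsection{Part (i)}
Let $C$ cut $S$ into planar pieces. Take $\lambda=\exp(\epsilon^2)$ with $\epsilon\ne0$ small. Then \eqref{eq:comm} is non-zero, so \eqref{eq:pants} and Lemma~\ref{lem:6} provide $b$-transverse representations of all the pieces, for a common $b$. On the open set of Lemma~\ref{lem:5}, a curve is elliptic exactly when it does not cross $C$. So the characters in this set are unbounded, and $C\subset C(\rho)$. Any other elliptic curve is non-peripheral in some piece, where it crosses another elliptic curve. Hence $C(\rho)=C$.

Now let $C=\emptyset$. Take a pants decomposition in which every curve borders two different pairs of pants, and a handlebody in which these curves bound discs. Each of them crosses a curve contained in the two adjacent pairs of pants, and that curve is also null-homotopic in the handlebody. We obtain a finite family of curves such that every element of $\cS$ crosses one of them.

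Let $\rho$ be an unbounded absolutely irreducible representation which factors through the free fundamental group of the handlebody. All curves of the family have trace $2$ at $\rho$. So they are elliptic on a neighborhood of $\rho$, where the canonical multicurve is therefore empty. A small enough neighborhood consists of unbounded characters.

\subsection{Part (ii)}
Take $\lambda=p-1$. As $p$ is odd, we have $a=1$. Moreover $\tau\equiv-2\bmod p$, so \eqref{eq:comm} is a unit, and \eqref{eq:pants} is $0$-transverse. Lemma~\ref{lem:5} applies with $b=0$ and any $m_j\ge2$. The two bounds in \eqref{eq:bounds} coincide, and \eqref{eq:length} turns them into \eqref{eq:exact}. \qed

\section{Proof of Theorem~\ref{thm:3}}\label{sec:3}
\subsection{A rational parametrization}
In \cite[Theorem~2]{K14}, the equation which closes up the surface becomes explicitly solvable when the horocycle is based at a fixed point of a simple curve. We use a matrix version of this idea.

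Write the relation of $\pi$ as $b_1a_1b_1^{-1}=wa_1$, where $w\equiv\prod_{l\ge2}[a_l,b_l]$. Consider tuples
\begin{equation}
(x,t,A_2,B_2,\dots,A_g,B_g)\in\mathbb{G}_m^2\times SL(2)^{2g-2},
\end{equation}
and put $W\equiv\prod_{l\ge2}[A_l,B_l]$ and $A_1\equiv\operatorname{diag}(x,x^{-1})$. Let $\Omega$ be the Zariski open set where $x^2\ne1$ and $W_{21}\ne0$.

If all $A_l,B_l$ with $l\ge2$ are conjugated by the upper unipotent matrix with entry $s$, then $W_{21}$ does not change, and $\tr(WA_1)$ increases by $sW_{21}(x-x^{-1})$. We do this with the unique $s$ for which $M\equiv WA_1$ acquires the trace $x+x^{-1}$. The vectors $v_\pm\equiv(x^{\pm1}-M_{22},M_{21})$ are then eigenvectors of $M$, and $\Delta\equiv\det(v_+,v_-)=(x-x^{-1})M_{21}\ne0$. Let $B_1$ be the matrix with columns $tv_+$ and $v_-/(t\Delta)$, so that $B_1A_1B_1^{-1}=WA_1$.

This defines a morphism over $\Q$,
\begin{equation}
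\Theta\colon\Omega\to\operatorname{Hom}(\pi,SL(2)).
\end{equation}
Over any field $K$ of characteristic zero, $\Theta(\Omega(K))$ contains every faithful representation for which $a_1$ has diagonal image. Indeed, for such a representation $x^2\ne1$, and $W_{21}\ne0$ because $a_1$ and $w$ do not commute. Moreover $s=0$, and every admissible $B_1$ has the above form.

\subsection{Approximation}
There are finitely many curves $\alpha_1,\dots,\alpha_r\in\cS$ such that each $\beta\in\cS$ is determined by the numbers $i(\beta,\alpha_l)$, see \cite{FLP}. Extend each $\alpha_l$ to a pants decomposition $P_l$, and choose $2r$ distinct odd primes $p_l,q_l$. We apply Theorem~\ref{thm:2}(ii) to $P_l$ twice. At the prime $p_l$, all weights are $2$. At the prime $q_l$, the weight of $\alpha_l$ is $3$ and the others are $2$.

For each of these primes $p$, choose a faithful representation $\rho_p$ in the resulting open set. The curve $a_1$ either crosses the pants decomposition, and then its trace is not integral, or belongs to it, and then $f_{a_1}^2-4$ is a non-zero square by Lemma~\ref{lem:5}. In both cases we may conjugate $\rho_p$ so that $\rho_p(a_1)$ is diagonal. Let $\rho_\infty\colon\pi\to SL(2,\R)$ be a lift of any Fuchsian representation, also with $\rho_\infty(a_1)$ diagonal.

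All these representations lie in the image of $\Theta$ over their respective fields. The variety $\Omega$ is smooth and rational, so it satisfies weak approximation. Hence there is a representation $\rho\colon\pi\to SL(2,\Q)$ arbitrarily close to $\rho_\infty$ and to all the $\rho_p$ at once. Since the Fuchsian representations form an open set, $\rho$ defines a point of Teichm\"uller space as close as we wish to the given one.

By \eqref{eq:exact}, the exponent of $q_l$ in the denominator of $\tr\rho(\beta)$ exceeds the exponent of $p_l$ by exactly $i(\beta,\alpha_l)$. So this denominator determines $\beta\in\cS$. Two geodesics of equal length have equal traces up to sign. If both are simple, they therefore coincide. \qed

\end{document}
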